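\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Div}{\mathop{\mathrm{div}}\nolimits}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\begin{frontmatter}
\title{Gibbs measures and Euler equations for a Newtonian gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
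Two species of particles in three dimensions, moving by Newton's
equations under pair forces, are studied in the thermodynamic limit.
Like particles have a soft-sphere core. We show that any smooth,
non-negative, finite-range potential between unlike particles has an
arbitrarily small smooth modification for which Boltzmann's ergodic
hypothesis holds: the ergodic components of local limits of space-time
averages are Gibbs measures whenever both species are present. For the
same potential we derive the incompressible Euler equations at small
Mach number and the isentropic compressible Euler equations at high
density, for as long as their solutions are smooth. The dynamics has no
noise, the kinetic energy is $|p|^2/2$, and the potential does not
depend on any scaling parameter.
\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec:1}

A classical gas is described in equilibrium by a Gibbs measure on a
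configuration space, and on large scales by the equations of fluid
mechanics. Both descriptions rest on the belief that Newton's equations
drive a large system locally to a Gibbs measure. This is the form of
Boltzmann's ergodic hypothesis that matters in the thermodynamic limit.

For stochastic dynamics the link with Gibbs measures is well understood.
Albeverio, Kondratiev and R\"ockner \cite{AKR} characterized canonical
Gibbs measures by an integration-by-parts formula, and used it to
construct a reversible diffusion and to study its ergodicity. Bogachev
and Daletskii \cite{BD} carried this construction over to Gibbs cluster
measures, by attaching independent marks to the particles and then
projecting. In these works the measure is given and a dynamics is built
to fit it.

For Newtonian dynamics one has to go the other way. Morrey \cite{Mo}
explained how local equilibrium would lead to the Euler equations. Olla,
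Varadhan and Yau \cite{OVY} obtained a theorem, using the relative
entropy method \cite{Yau}, after making two changes to the mechanics.
They added a weak conservative noise, and they replaced $|p|^2/2$ by a
kinetic energy with bounded gradient. The stationary states of such noisy
systems were classified in \cite{FFL,LO,FLO}. Without noise, fluid
equations have been derived in regimes where the interaction is rescaled
with the number of particles. These include the Boltzmann--Grad limit,
treated by Deng, Hani and Ma \cite{DHM}, and supercritical mean-field
limits \cite{HKI}. A heat equation has been obtained for a chain driven
by an external chaotic force \cite{CLO}. For a fixed pair potential at
positive density the problem is regarded as open; see the recent
discussions in \cite{BGSS,PS}.

Our aim is to construct pair potentials for which the ergodic hypothesis
and Euler limits can be proved with neither change to the mechanics. We
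consider a binary mixture and modify the potential between unlike
particles by a non-negative smooth function, smaller than any prescribed
positive continuous function. For the resulting system we prove the
ergodic hypothesis (Theorem~\ref{th:erg}). We then derive the
incompressible Euler equations (Theorem~\ref{th:inc}) and the isentropic
compressible Euler equations (Theorem~\ref{th:comp}). In both cases the
volume first tends to infinity at fixed density; afterwards the Mach
number tends to zero, or the density to infinity.

The modification consists of layers of very low and thin corrugated
steps. If an independent random phase is attached to each passage through
a step, the steps act as a conservative noise. On finitely many tori
these marks can be replaced by a fixed corrugation (Section~\ref{sec:3}).
Each layer therefore serves as noise for a finite range of volumes, after
which the next layer takes over. The main difficulty is that a layer
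which has ceased to be random is still present, and its forces are
enormous. We make all steps push one species in almost the same
direction, and obtain bounds that do not depend on their thickness
(Section~\ref{sec:2}). The noise then yields an integration-by-parts
formula, which identifies the local limits (Section~\ref{sec:4}). The
Euler limits need only the balance of mass and momentum, so the cubic
energy current that led to the modified kinetic energy in \cite{OVY}
does not appear (Section~\ref{sec:5}).

Several ingredients are borrowed. Obtaining noise from frozen scatterers
by excluding self-intersections goes back to \cite{Ga,KP,BBS}. The use
of forward and backward martingales comes from \cite{LZ}. The passage
from Maxwellian momenta to Gibbsian positions follows the plan of
\cite{OVY,FFL}, and the treatment of collision invariants is related to
\cite{Sp}. Section~\ref{sec:5} uses the stability arguments of
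\cite{Da,Br,SR}.

We should say what is not proved. The potential is specially constructed
and is not central. Its gradient is integrable but need not be bounded.
The argument needs two species. We do not obtain the local energy
balance, and hence not the full non-isentropic Euler system.

\section{Pair potentials with rough layers}\label{sec:2}

Section~\ref{sec:2.1} fixes the model and Section~\ref{sec:2.2} the form
of the potential. The estimate on which everything else depends is proved
in Section~\ref{sec:2.3}.

\subsection{Configurations and dynamics}\label{sec:2.1}

A particle has a position $q\in\RR^3$, a momentum $p\in\RR^3$, unit mass,
and a species $+$ or $-$. Let $\varGamma$ be the space of configurations
with finitely many particles in each bounded region. For
$\ell\in\mathbb N$, an $\ell\mathbb Z^3$-periodic configuration is
identified with a finite configuration of $N$ particles on the torus
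$\TT^3_\ell$. In sums over pairs, $i$ runs over one period and $j$ over
the whole space. We put $x_{ij}=q_i-q_j$.

The following data are fixed throughout.
\begin{itemize}
\item An even potential $U\ge0$ between like particles. It is smooth off
the origin, vanishes for $|x|\ge1$, and equals $|x|^{-\alpha}$ near the
origin, where $\alpha>3$.
\item A function $V_0\in C_0^\infty(\RR^3)$ with $V_0\ge0$.
\item A continuous tolerance $\varpi$ with $0<\varpi(x)\le\re^{-|x|}$.
\end{itemize}
The potential between unlike particles will be a smooth function $V$ with
$0\le V-V_0\le\varpi$. To periodize it, fix a smooth
$\vartheta:\RR^3\to[0,1]$, equal to $1$ for $|x|\le2$ and positive exactly
for $|x|<3$, and put $V^\ell(x)=V(x)\vartheta(x/\ell)$. The Hamiltonian is
\begin{equation}\label{eq:H}
H=\frac12\sum_i|p_i|^2+\frac12\sum_{i,j\ \mathrm{like}}U(x_{ij})
+\sum_{i\in+,\ j\in-}V^\ell(x_{ij}).
\end{equation}
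Its flow exists for all times. It preserves $\cE:=N+H$ and the grand
canonical measure $\mu_\ell$, whose density with respect to the
Lebesgue--Poisson measure is proportional to $\re^{-H}$. Relative entropy
is denoted by $\Ent$. We often use the entropy inequality
$\EE_PX\le\Ent(P|\mu)+\log\EE_\mu\re^X$.

\begin{definition}
A family $(P_\ell)$ of initial distributions is \emph{regular} if
$\Ent(P_\ell|\mu_\ell)=O(\ell^3)$ and $P_\ell(\cE\le\ell^4)=1$.
\end{definition}

The second condition is a harmless truncation: local Gibbs measures
violate it with probability $O(\re^{-c\ell^4})$. Since
$\EE_{\mu_\ell}\re^{\cE/2}\le\re^{C\ell^3}$, a regular family satisfies
\[
M_\ell:=\ell^3+\EE\,\cE+\Ent(P_\ell|\mu_\ell)=O(\ell^3).
\]

Let $n_Q$ be the number of particles in a unit cube $Q$, and $U_Q$ the
energy of the like pairs in $Q$. Divide $Q$ into between $n_Q/32$ and
$n_Q/4$ equal cubes. At least $n_Q/4$ like pairs share a cube, so
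$U_Q\ge cn_Q^{1+\alpha/3}$ when $n_Q$ is large. Thus, for every $\eta>0$,
\begin{equation}\label{eq:ss}
n_Q^2\le\eta\,U_Q+C_\eta\one_{\{n_Q>0\}}.
\end{equation}
In particular $\sum_Qn_Q^2\le C\cE$, and $n_Q^2$ is uniformly integrable
under a bound on the mean energy.

\subsection{Layers}\label{sec:2.2}

Coordinates $x^1,x^2,x^3$ refer to an orthonormal basis whose first vector
has an irrational scalar product with every non-zero vector of
$\mathbb Z^3$. Write $x^\perp=(x^2,x^3)$. Fix a smooth non-increasing
function $S$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$,
such that the Fourier transform of $S'$ has no real zeros. To obtain one,
multiply a bump function by $\re^{\lambda y}$; all but countably many
$\lambda$ will do.

Take large radii $r_k\uparrow\infty$ and put $R_k=r_k^2$. Let
$\chi_k:\RR^3\to[0,1]$ be smooth, positive exactly for $r_k<|x|<2R_k$, and
equal to $1$ for $2r_k\le|x|\le R_k$. For $b=2,3$ let $\mathcal C_k^b$
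consist of the terms in $[-3R_k,3R_k]$ of a rational arithmetic
progression with step $\Delta_k$. All these sets are taken to be disjoint.
The $k$-th \emph{layer} is $W_k=h_k\chi_kY_k$, where
\begin{equation}\label{eq:Y}
Y_k(x)=\sum_{b=2,3}\ \sum_{c\in\mathcal C_k^b}
S\Bigl(\frac{x^1-c}{\eps_k}
+\theta_k\sin\Bigl(\frac{x^b}{\eps_k}+\omega_c(x^\perp)\Bigr)\Bigr).
\end{equation}
Here $0<\theta_k\le1/4$, and the phases $\omega_c$ are smooth functions
with $|\nabla\omega_c|\le1/\eps_k$. Our potential is
\begin{equation}\label{eq:V}
V=V_0+\sum_{k\ge1}(W_k+V_k'),
\end{equation}
where $V_k'\in C_0^\infty$ is non-negative and vanishes for
$|x|\le r_k/4$. The sum is locally finite, so $V$ is smooth.

We always take $h_k$ and $V_k'$ so small that
\[
V_k'+|\nabla V_k'|+h_k(\chi_k+|\nabla\chi_k|)\,
\#(\mathcal C_k^2\cup\mathcal C_k^3)\le2^{-k}\varpi
\]
and $\int|x||\nabla W_k|\,\rd x\le2^{-k}$. Neither condition restricts
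$\eps_k$ or the phases, because $Y_k$ is monotone in $x^1$ and
$|\nabla Y_k|\le2|\partial_1Y_k|$. The force exerted on a $+$ particle by
a $-$ particle is then the sum of a \emph{soft} force, bounded by
$C\re^{-|x|}$, and the \emph{hard} forces
$f_k=-h_k\chi_k\vartheta(\cdot/\ell)\nabla Y_k$. The latter satisfy
\begin{equation}\label{eq:cone}
f_k^1\ge0,\qquad|f_k^\perp|\le2\theta_kf_k^1 .
\end{equation}

\subsection{A bound on the hard forces}\label{sec:2.3}

For a trajectory on $[0,t]$ put
\[
\Phi_k=\int_0^t\sum_{i\in+,\ j\in-}f_k^1(x_{ij})\,\rd s,\qquad
\Phi=\sum_kR_k\Phi_k .
\]

\begin{lemma}\label{lm:force}
Suppose that each $\theta_k$ is small enough, and that each $h_k$ is small
enough given $\theta_k$ and the sets $\mathcal C_k^b$. Then, for all
initial laws carried by $\{\cE\le\ell^4\}$ and all $t\ge\sqrt\ell\ge2$,
\begin{equation}\label{eq:force}
R_k\,\EE\,\Phi_k\le2^{-k}\,tM_\ell\qquad(k\ge1).
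\end{equation}
The smallness conditions do not depend on the thicknesses $\eps_j$, the
phases, or the functions $V_j'$.
\end{lemma}

\begin{proof}
Fix $k$. Call a quantity \emph{negligible} if our choice of parameters can
make its mean smaller than any prescribed multiple of $tM_\ell+\EE\Phi$.
It suffices to show that $\Phi_k$ is negligible. Indeed, $\EE\Phi$ is
finite because only finitely many layers are present on the torus. Taking
the multiple $2^{-k-1}/R_k$ and summing gives $\EE\Phi\le tM_\ell$, and
\eqref{eq:force} follows. Put $\Theta=t\cE+\Phi$.

\emph{Step 1: crowded regions.} Let $d_i$ be the distance from $i$ to the
nearest like particle. For small $\delta>0$ consider the space-time set
$Z=\{(s,q_i(s)):d_i(s)\le\delta\}$. From a point of $Z$, follow the
particle forward or backward in time until $d_i=2\delta$, or it has moved
a unit distance, or a unit of time has passed. On this piece of trajectory
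the integral of $1+|p_i|+|\dot d_i|/\delta$ is at least $1$.

At any time, at most $C\delta^3\cE$ particles have $d_i\le2\delta$. By
Cauchy--Schwarz their speeds sum to at most $C\delta^{3/2}\cE$. Each
particle is the nearest like neighbour of at most twelve others, so the
same bound holds for the sum of their $|\dot d_i|$. Hence $Z$ meets at
most $C\sqrt\delta\,t\cE$ unit space-time cells.

Let $\Lambda\ge10R_k$. Let $\zeta(s,q)\in[0,1]$ be $1/\Lambda$-Lipschitz,
equal to $1$ within distance $\Lambda$ of $Z$ and to $0$ beyond distance
$2\Lambda$. Differentiate $\sum_{i\in+}\zeta(s,q_i)p_i^1$ and integrate
over $[0,t]$. All hard forces contribute non-negative terms. The remaining
terms are bounded as follows.
\begin{itemize}
\item The derivative of $\zeta$ contributes at most $Ct\cE/\Lambda$. So
do the like forces, by antisymmetry and $|x||\nabla U|\le C(U+1)$.
\item By Cauchy--Schwarz and \eqref{eq:ss}, the soft forces contribute at
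most $Ct\cE(\eta+C_\eta\Lambda^4\sqrt\delta)^{1/2}$.
\item The boundary terms are at most $2\cE$, and vanish if $Z$ is empty.
If $Z$ is not empty then $\delta^{-\alpha}\le\cE\le\ell^4\le t^8$. So they
are at most $2\delta^{\alpha/8}t\cE$.
\end{itemize}
Choosing $\Lambda$, then $\eta$, then $\delta$, we see that the part of
$\Phi_k$ weighted by $\zeta(s,q_i)$ is negligible.

For the remaining part use a weight $\xi_{ij}=\zeta'(s,q_i)\chi'(x_{ij})$
with values in $[0,1]$ and Lipschitz factors. Here $\zeta'$ vanishes
within distance $\Lambda/2$ of $Z$ and equals $1$ beyond distance
$\Lambda$, while $\chi'$ equals $1$ for $|x|\le2R_k$ and vanishes for
$|x|\ge3R_k$. Where $\xi_{ij}\ne0$, like particles near $i$ and $j$ are
$\delta$-separated. So each particle belongs to at most $C_k$ such pairs,
and the like forces on $i$ and $j$ are at most $C_k$. Write $v=p_i-p_j$
and $\varrho=(1+|v^\perp|^2)^{1/2}$. Then
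\begin{equation}\label{eq:xi}
\int_0^t\sum_{i,j}\bigl(\xi_{ij}(1+|v|+|\dot v|)
+\varrho\,|\dot\xi_{ij}|\bigr)\rd s\le C_k\Theta .
\end{equation}

\emph{Step 2: slow pairs.} Let $\kappa>0$. Take a smooth odd $\psi$ with
$0\le\psi'\le1$, $\psi'=1$ on $[-\kappa,\kappa]$, and $\psi'=0$ off
$[-2\kappa,2\kappa]$. We have
\[
\frac{\rd}{\rd s}\bigl(\varrho\,\psi(v^1/\varrho)\bigr)
=\psi'(v^1/\varrho)\,\dot v^1+O(\kappa|\dot v|).
\]
By \eqref{eq:cone}, every hard force acting on $i$ or on $j$ increases
$v^1$. Thus $\dot v^1\ge f_k^1(x_{ij})-C_k(g_i+g_j)$, where
$g_i=\sum_l\re^{-|x_{il}|}\ge1$. Differentiating
$\sum\xi_{ij}\varrho\psi(v^1/\varrho)$ and using \eqref{eq:xi} gives
\[
\int_0^t\sum\xi_{ij}\one_{\{|v^1|\le\kappa\varrho\}}f_k^1\,\rd s
\le C_k\kappa\Theta
+C_k\int_0^t\sum\xi_{ij}\one_{\{|v^1|\le2\kappa\varrho\}}(g_i+g_j)\,\rd s .
\]
Since $\sum\xi_{ij}(g_i+g_j)^2\le C_k\cE$, it is enough to show that the
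time integral of $\sum\xi_{ij}\one_{\{|v^1|\le2\kappa\varrho\}}$ is
negligible for small $\kappa$.

Pairs with $\varrho>\kappa^{-1/2}$ contribute at most $C_k\kappa\cE$ at
each time. The others contribute at most $C_kX$. Here $X$ counts the $+$
particles that have at most $C_k$ unlike particles within distance $3R_k$,
one of them with $|v^1|\le2\sqrt\kappa$. Under $\mu_\ell$, condition on
all positions and on the momenta of species $-$. The events counted by $X$
are then independent, with probabilities at most $C_k\sqrt\kappa$. So for
any $A$ and small enough $\kappa$,
\[
\EE_{\mu_\ell}\re^{AX}\le\EE_{\mu_\ell}2^N\le\re^{C\ell^3}.
\]
Relative entropy is conserved, and therefore $\EE X\le CM_\ell/A$ at all
times.

\emph{Step 3: fast pairs.} Take $\theta_k\le\kappa/8$. Let $\psi_1$ be
smooth, odd and non-decreasing, zero on $[-\kappa/2,\kappa/2]$, and equal
to $1$ on $[\kappa,\infty)$. If $|v^1|\ge\kappa\varrho/2$, then by
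\eqref{eq:cone} $f_k\cdot v$ has the sign of $v^1$ and
$|f_k\cdot v|\ge\kappa f_k^1/4$. Differentiate
$\sum\xi_{ij}\psi_1(v^1/\varrho)W_k(x_{ij})\vartheta(x_{ij}/\ell)$. The
terms in which $Y_k$ is not differentiated carry a factor $h_k$, so
\eqref{eq:xi} yields
\[
\frac\kappa4\int_0^t\sum\xi_{ij}\one_{\{|v^1|\ge\kappa\varrho\}}f_k^1\,\rd s
\le C_k'h_k\Theta .
\]
The constant depends on $\kappa$ and on the number of steps, but not on
$\eps_k$. This part is negligible for small $h_k$.
\end{proof}

\section{Random scattering and its deterministic realization}\label{sec:3}

We first replace layers by random scattering planes
(Section~\ref{sec:3.1}) and prove an exponential estimate for them
(Section~\ref{sec:3.2}). In Section~\ref{sec:3.3} the planes are turned
back into smooth layers, one layer at a time, while the estimate is kept.

\subsection{Ideal layers}\label{sec:3.1}

After magnification by $1/\eps_k$, the passage of a pair through one step
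is governed by
\begin{equation}\label{eq:micro}
\dot y=v,\qquad\dot v=-2h'\,\nabla S(y^1+\theta_k\sin y^b),
\end{equation}
where $h'\ge0$ is a constant and the total momentum of the pair is fixed.
An incoming trajectory is specified by its velocity and by its
\emph{phase} $\omega\in\RR/2\pi\mathbb Z$, the value of $y^b$ at which the
incoming line meets $\{y^1=0\}$.

Take $y^\perp$ modulo $2\pi$. Then the part of the strip $|y^1|\le2$ with
bounded energy has finite Liouville measure. By Poincar\'e recurrence,
almost every incoming trajectory leaves the strip, either transmitted or
reflected. The scattering map is smooth on an open set of full measure and
preserves the flux measure $|v^1|\,\rd v\,\rd\omega$.

To make layer $k$ \emph{ideal}, replace $Y_k(x)$ by the number of its
planes $\{x^1=c\}$ with $c>x^1$. Between these planes the motion is
Hamiltonian. When $x_{ij}$ reaches a plane at a point where
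$h'=h_k\chi_k\vartheta(\cdot/\ell)>0$, the pair has a \emph{collision}:
its relative velocity is changed by the scattering map, with a new
independent uniform phase. A \emph{hybrid system} is one in which some
layers are ideal and the others are as in \eqref{eq:Y}. The energy $H$ is
conserved, and $\mu_\ell$ is defined as before. By our choice of basis,
different planes stay different on the torus.

For fixed $N$, let $\Sigma$ be the flux of $\mu_\ell$ through the
collision hypersurfaces. It is a finite measure, and the scattering
carries its incoming part to its outgoing part. Conditional expectations
given the incoming or the outgoing state of a collision are taken with
respect to $\Sigma\otimes\rd\omega/2\pi$.

\begin{lemma}\label{lm:hybrid}
A hybrid system started from $\mu_\ell$ is stationary. Almost surely it
has finitely many collisions in bounded time intervals, all transversal
and no two simultaneous. Let $w\ge0$ be a function of the incoming state
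and the phase. If $\EE[w\,|\,\mathrm{in}]\le1$, or if
$\EE[w\,|\,\mathrm{out}]\le1$, then the product of $w$ over the collisions
in $[0,t]$ has mean at most $1$.
\end{lemma}

\begin{proof}
The smooth flow maps $\mu_\ell$ at time $0$, together with the outgoing
flux $\Sigma\otimes\rd s$, injectively and with preservation of measure
into $\mu_\ell$ at time $t$ together with the incoming flux. By induction
on $n$, the intensity of the first $n$ collisions is therefore at most
$\Sigma\otimes\rd s$. So the mean number of collisions is finite, and
tangential or simultaneous collisions have probability zero. The law at
time $t$ is at most $\mu_\ell$, hence equal to it.

If $\EE[w\,|\,\mathrm{out}]\le1$, the same induction applies to the
weighted measures, and the weighted law at time $t$ is at most $\mu_\ell$.
If $\EE[w\,|\,\mathrm{in}]\le1$, the product is a supermartingale.
\end{proof}

\subsection{An exponential estimate}\label{sec:3.2}

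A rooted configuration $(p,\gamma)$ consists of the momentum of a
distinguished particle, placed at the origin, and the configuration of the
other particles. We use cylinder functions
\[
A(\gamma)=F(\langle\psi_1,\gamma\rangle,\dots,\langle\psi_n,\gamma\rangle),
\qquad F\in C_b^\infty(\RR^n).
\]
Each $\psi_a$ is smooth. It either has compact support in $(q,p)$, or is
independent of $p$ and has compact support in $q$.

\begin{definition}
A \emph{test function} for a given species of the root is
$f=\varphi(p)A(\gamma)$, with $\varphi\in C_0^\infty$ or $\varphi=1$, that
has the following property for some $\delta>0$. The factor $A$ vanishes
whenever the root, or a particle in the support of a momentum-dependent
$\psi_a$, has a like neighbour within distance $\delta$. We call $f$
\emph{simple} if no $\psi_a$ depends on momenta.
\end{definition}

We write $f_i$ for the value of $f$ with root $i$. Only boundedly many
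roots per unit volume have $f_i\ne0$. Enumerate a countable set of test
functions such that every test function is a pointwise limit, with its
first derivatives, of members having common bounds, supports and $\delta$.
We may assume that $r_k$ exceeds the ranges of the first $k$ members. A
pair $(f,g)$, for species $+$ and $-$ respectively, is \emph{admissible}
if the two factors $\varphi$ have compact supports and $v^1=p^1-p'^1$ has
a constant non-zero sign on the product of these supports.

Let $K=K_0*K_0$, where $K_0$ is a smooth even probability density
supported in $\{|x|<1/4\}$. Let $K_k(x)$ be $R_k^{-3}K(x/R_k)$ multiplied
by a fixed smooth function of $x/r_k$ that vanishes for $|x|\le3r_k$ and
equals $1$ for $|x|\ge4r_k$. For $\ell\ge10R_k$ and an admissible pair
among the first $k$ test functions, put
\[
G_{ij}=K_k(x_{ij})f_ig_j,\qquad
D_b=v^1\partial_{v^b}-v^b\partial_{v^1}\quad(b=2,3),
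\]
where the derivatives are taken at fixed $p_i+p_j$. Choose also
$\widetilde G_{ij}\ge0$, of the same form, supported where $\chi_k=1$ and
$v^1$ has the same sign. We require $\widetilde G\ge1$ at all states
obtained from $\{G\ne0\}$ by a sufficiently small change of $p_i$ and
$p_j$.

For a function $J$ on $[0,t]$, let $\|J\|$ be its total variation plus
$|J(0)|+|J(t)|$. On the supports of our functions, the like force on any
particle whose momentum enters is bounded by a constant times the number
of its neighbours. Hence, if no layer is ideal and $t\ge1$,
\begin{equation}\label{eq:var}
\mathcal V:=\sum_{i,j}\bigl(\|D_bG_{ij}/v^1\|+\|\widetilde G_{ij}\|\bigr)
\le C_k(t\cE+\Phi).
\end{equation}
Here $C_k$ does not depend on the parameters of the layers. Also
$\sum\widetilde G_{ij}\le C_k\ell^3$, and $\sum|D_bG_{ij}|\le C\ell^3$
with $C$ depending only on $f$ and $g$.

We fix $\Delta_k\le1/(kC_k)$. Given $\theta_k$ and $h_k$, we fix
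$t_k\ge\max(1,2k\Delta_k/h_k^3)$ and define, for trajectories on
$[0,t_k]$,
\begin{equation}\label{eq:B}
B=\frac{h_k^3}{2\Delta_k}\Bigl(\pm\int_0^{t_k}\sum_{i,j}D_bG_{ij}\,\rd s
-\frac{t_k\ell^3}k-\Delta_k\mathcal V\Bigr).
\end{equation}
For each $k$ and $\ell$ there are at most $4k^2$ such functionals. They
are bounded above.

\begin{lemma}\label{lm:exp}
If $\theta_k$ and then $h_k$ are small enough, then
$\EE_{\mu_\ell}\re^B\le1$ in every hybrid system in which layer $k$ is
ideal, for all $\ell\ge10R_k$.
\end{lemma}

\begin{proof}
We drop the index $k$ and consider the planes in $\mathcal C^b$. Use $v^b$
and $|v|^2$ as coordinates in place of $v^b$ and $v^1$. Then $\Sigma$ has
density proportional to $\re^{-H}$, and $\partial_{v^b}$ becomes
$\partial:=D_b/v^1$.

Near the support of $\widetilde G$, and for small $h$, every collision is
a transmission. It shifts $|v|^2$ by a constant $\pm4h$ and changes $v^b$
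by $hz+O(h^2)$, smoothly in all variables, where
\[
z=-2\theta\int S'\bigl(sv^1+\theta\sin(\omega+sv^b)\bigr)
\cos(\omega+sv^b)\,\rd s .
\]
As $\theta\to0$, $z/\theta$ tends to a first harmonic in $\omega$, which
is non-zero by the choice of $S$. So for small $\theta$ the variance of
$z$ in $\omega$ is bounded below. Put
$\phi=G\,(z-\EE_\omega z)/\mathrm{Var}_\omega z$. Then
$\EE[\phi\,|\,\mathrm{in}]=0$.

For fixed $\omega$ the scattering is a diffeomorphism close to the
identity, and it conserves $H$. Changing variables, and using
$\EE_\omega\phi=0$ and $\EE_\omega(\phi z)=G$, we get
\[
\phi^*:=\EE[\phi\,|\,\mathrm{out}]=-h\,\partial G+O(h^2)\widetilde G,
\]
with the right side evaluated at the outgoing state. For $|a|\le1$, the
weights
\[
\exp\bigl(a\phi-Ca^2\widetilde G\bigr)\qquad\text{and}\qquad
\exp\bigl(-a(\phi-\phi^*)-Ca^2\widetilde G\bigr)
\]
satisfy the first and the second hypothesis of Lemma~\ref{lm:hybrid}
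respectively. All other collisions are given weight $1$. Taking
$a=\mp h^2$ and applying Cauchy--Schwarz, we obtain
\begin{equation}\label{eq:coll}
\EE_{\mu_\ell}\exp\Bigl(\frac{h^3}2\sum_{\mathrm{collisions}}
\bigl(\pm\partial G-Ch\widetilde G\bigr)\Bigr)\le1 .
\end{equation}

Let $J$ be $\partial G_{ij}$ or $\widetilde G_{ij}$ along a trajectory.
Let $y=(x_{ij}^1-c)/\Delta$ for some $c\in\mathcal C^b$. The sum of $J$
over the collisions of the pair is $\pm\int J\,\rd\lfloor y\rfloor$, the
sign being that of $v^1$. Integrating the fractional part of $y$ by parts,
\[
\Bigl|\Delta\sum_{\mathrm{collisions}}J-\int_0^{t_k}J\,|v^1|\,\rd s\Bigr|
\le\Delta\|J\| .
\]
Insert this in \eqref{eq:coll}. For small $h$ we have $Ch\le1$ and
$Ch\sum\widetilde G_{ij}|v^1|\le\ell^3/k$, which gives the claim.
\end{proof}

\subsection{The choice of the potential}\label{sec:3.3}

Fix all $\theta_k$, $h_k$ and $t_k$ in accordance with
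Lemmas~\ref{lm:force} and~\ref{lm:exp}. Take integers $L_k\uparrow\infty$
with $L_{k-1}\ge\max(10R_k,t_k^4,k)$. For $\ell>L_0$ define $k(\ell)$ by
$L_{k-1}<\ell\le L_k$. The functionals \eqref{eq:B} with $k=k(\ell)$ are
said to \emph{belong to} $\ell$.

We call the curves $s\mapsto x_{ij}(s)\in\TT_\ell^3$, for unlike pairs,
the \emph{tracks}. They are \emph{simple} if the map
$(s,i,j)\mapsto x_{ij}(s)$ is injective.

\begin{lemma}\label{lm:simple}
In any hybrid system one can add an arbitrarily small $V_k'$ so that, for
all $\ell$ with $r_k/3<\ell\le L_k$, the tracks are almost surely simple.
\end{lemma}

\begin{proof}
Choose non-negative bumps $\phi_n$ in the annulus $r_k/4<|x|<2L_k$. For
every rational ball in the annulus they should include a family whose
linear span is dense in the smooth functions supported in that ball. Put
$V_k'=\sum a_nc_n\phi_n$, with $a_n$ independent and uniform on $[0,1]$
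and with $c_n>0$ decreasing rapidly. Each point of $\TT_\ell^3$ has a lift
with $\ell\le|x|<2\ell$, which lies in the annulus and has
$\vartheta(x/\ell)=1$. By Fubini's theorem it suffices to prove
simplicity, for fixed $\ell$, $N$ and time interval, almost surely with
respect to the $a_n$, the initial data and the phases.

The conditions $p_i=p_j$, and $x_{ij}=x_{i'j'}$ for different pairs, have
codimension three. By Lemma~\ref{lm:hybrid} they almost surely never hold.
Nor does a track reverse its direction at a collision. At a reflection of
the pair itself, $|v|$ and one component of $v^\perp$ are conserved, so
that component would have to vanish. At a collision of $i$ with a third
particle, $p_j$ would have to lie on a given segment, and likewise with
$i$ and $j$ exchanged. These events are null for the flux. So coincidences
between tracks can only occur with a time lag bounded below.

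Suppose that there is a coincidence. There is then a first time $s_*$ at
which some $x_{ij}(s_*)$ lies on an earlier piece of track. Choose a
rational $s_0<s_*$ later than that piece, with no collision in
$[s_0,s_*)$. Take a point $x_{ij}(s_*-\tau)$ with small $\tau>0$. By the
minimality of $s_*$, we can choose it so that a small rational ball $O$
around it is visited up to time $s_*$ only by this one passage.

Varying the coefficients of bumps supported in a lift of $O$ leaves the
trajectory on $[0,s_0]$ unchanged. To first order, such bumps give the
pair any impulse orthogonal to $v$. An impulse $\iota$ moves
$x_{ij}(s_*)$ by $2\tau\iota+o(\tau)|\iota|$. Hence there are two
coefficients $a_m,a_n$ for which $(a_m,a_n,s)\mapsto x_{ij}(s)$ is a local
diffeomorphism. Here the smooth flow is continued beyond $s_*$ if
necessary. The tracks up to time $s_0$ are curves of finite length which
do not depend on $(a_m,a_n)$. Their preimage projects to a null set of
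values of $(a_m,a_n)$. There are countably many choices of $s_0$, $O$, $m$
and $n$, so coincidences have probability zero.
\end{proof}

\begin{proposition}\label{pr:V}
The functions $V_k'$, the thicknesses $\eps_k$ and the phases $\omega_c$
can be chosen so that the Hamiltonian flow with the potential
\eqref{eq:V} satisfies $\EE_{\mu_\ell}\re^B\le C\re^\ell$ for every
$\ell>L_0$ and every $B$ that belongs to $\ell$.
\end{proposition}

\begin{proof}
Start with all layers ideal and all $V_k'=0$. At step $k$ we choose $V_k'$
and make layer $k$ smooth. We claim that this can be done while increasing
\[
Z_k=\sum_{L_0<\ell\le L_k}\re^{-\ell}
\sum_{B\text{ belonging to }\ell}\EE_{\mu_\ell}\re^B
\]
by at most $2^{-k}$. By Lemma~\ref{lm:exp}, the expectations with
$\ell>L_{k-1}$ are at most $1$ before step $k$. So the claim keeps $Z_k$
below $1+\sum_\ell4\ell^2\re^{-\ell}$. On each torus the system stops
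changing after finitely many steps and then has no ideal layer. The
proposition follows.

To prove the claim, we may work with fixed $\ell$ and $N$, because $B$ is
bounded above. Say that trajectories converge if positions converge
uniformly and momenta converge at all times other than collision times.
Total variation is lower semicontinuous, so $B$ is upper semicontinuous
for this convergence. Almost every hybrid trajectory is a finite
composition of smooth flows and smooth scattering maps. It therefore
depends continuously on $V_k'$, and so does $\mu_\ell$ in total variation.
By Lemma~\ref{lm:simple} we can make the tracks simple at an arbitrarily
small cost in $Z_k$.

Now let $\eps=\eps_k\to0$. Consider first an auxiliary system with layer
\eqref{eq:Y}, in which a pair receives a new independent uniform constant
phase whenever it enters a slab $|x^1-c|<2\eps$. The phase of the incoming
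line in \eqref{eq:micro} is then uniform and independent of the past. We
couple it with the phase used by the ideal system. After magnification by
$1/\eps$, the equations of the pair inside the slab converge to
\eqref{eq:micro}. By induction on the collisions, the auxiliary
trajectories converge almost surely to the ideal ones, and each visit to a
slab takes time $O(\eps)$.

Next take a uniformly shifted grid of squares of side $\sqrt\eps$ in the
$x^\perp$-plane. For each plane $c$ and each square, let $\omega_c$ be an
independent uniform constant on the square with a margin of width
$\eps^{3/4}$ removed. Interpolate smoothly in the margins, with gradient
$O(\eps^{-3/4})$. This system can be coupled to agree with the auxiliary
one until a visit to a slab meets a margin or reuses a square. The first
event has vanishing probability because of the random shift. The second
has vanishing probability because the limiting tracks are simple. The
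probability that a pair starts inside a slab also vanishes, and the
measures $\mu_\ell$ converge in total variation.

By Fatou's lemma, the upper limit of the mean of $Z_k$ over the random
phases is at most its value for the ideal layer. Some small $\eps$ and
some realization of the phases therefore satisfy the claim.
\end{proof}

From now on $V$ is the potential given by Proposition~\ref{pr:V}. It is a
fixed smooth function with $0\le V-V_0\le\varpi$, and all dynamics is
Newtonian.

\begin{proposition}\label{pr:con}
For a regular family, times $T_\ell\ge\sqrt\ell$, an admissible pair from
our countable set, and $k=k(\ell)$,
\begin{equation}\label{eq:con}
\lim_{\ell\to\infty}\frac1{T_\ell\ell^3}\,
\EE\int_0^{T_\ell}\sum_{i,j}K_k(x_{ij})\,D_b(f_ig_j)\,\rd s=0 .
\end{equation}
\end{proposition}

\begin{proof}
Divide $[0,T_\ell]$ into intervals of length $t_k\le\ell^{1/4}$. The
remainder contributes $o(1)$. On each interval apply the entropy
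inequality to $B$, with both signs, and use Proposition~\ref{pr:V} and
\eqref{eq:var}. The mean of the integral over the interval is at most
$Ck^{-1}(t_kM_\ell+\EE\Phi)$ in absolute value, with $\Phi$ taken over
that interval. Sum over the intervals and use Lemma~\ref{lm:force}. The
result is $O(1/k)$.
\end{proof}

\section{Integration by parts and the ergodic hypothesis}\label{sec:4}

We introduce local limits in Section~\ref{sec:4.1}. Their momenta are
identified from \eqref{eq:con} in Section~\ref{sec:4.2}, and their
positions from the equations of motion in Section~\ref{sec:4.3}.

\subsection{Local limits}\label{sec:4.1}

Fix a regular family and times $T_\ell\ge\sqrt\ell$. Observe the periodic
configuration at a uniform time in $[0,T_\ell]$, from a uniform point of
the torus. This gives a translation-invariant measure on $\varGamma$.

Let $\pi$ be the Poisson measure with intensity
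$\re^{-|p|^2/2}\,\rd q\,\rd p$ for each species. On the torus
$\rd\mu_\ell/\rd\pi\le\re^{C\ell^3}$. So the entropy of our measures
relative to $\pi$ is bounded by a constant times the volume. Along
subsequences they converge on all bounded local functions (see the
Appendix). A limit $\bar\nu$ is called a \emph{local limit}. Write its
ergodic decomposition as $\bar\nu=\int\nu\,\Pi(\rd\nu)$.

Almost every component $\nu$ has finite specific entropy and energy. In
particular, its one-particle momentum laws are absolutely continuous. Its
densities are denoted by $\rho_\pm$. For a function $f$ of a rooted
configuration, $\nu(f)$ is the mean of $\sum_if_i$ per unit volume. If
$\rho_s>0$, then $\EE_sf=\nu(f)/\rho_s$ is the Palm expectation for
species $s$.

By Lemma~\ref{lm:force}, the hard forces of the layers $k>n$, weighted by
$R_k$, have mean $O(2^{-n})$ per unit volume, uniformly in $\ell$. The
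remaining unlike forces are bounded by exponentially weighted particle
counts, and are uniformly integrable by \eqref{eq:ss}. Therefore unlike
forces and their first moments in $x_{ij}$ are integrable under $\bar\nu$,
and their means pass to the limit.

\subsection{The momenta}\label{sec:4.2}

\begin{lemma}\label{lm:max}
For $\Pi$-almost every $\nu$ with $\rho_+\rho_->0$ there are $\beta>0$ and
$\bar p\in\RR^3$ with the following property. Given the positions and
species, the momenta are independent Gaussian vectors with mean $\bar p$
and covariance $\beta^{-1}I$.
\end{lemma}

\begin{proof}
Observe the configuration simultaneously from the uniform point $x$ and
from $x+y$, where $y$ has density $R_k^{-3}K(y/R_k)$ and $k=k(\ell)$.
Along a subsequence the joint law converges. The limit is invariant under
separate translations of the two configurations. So it equals
$\int\nu_1\otimes\nu_2\,\Pi_2(\rd\nu_1,\rd\nu_2)$, with $\nu_1,\nu_2$
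ergodic, and both marginals of $\Pi_2$ equal $\Pi$.

The function $D_b(fg)$ is a finite sum of products of test functions.
Hence \eqref{eq:con} gives
\[
\int(\nu_1\otimes\nu_2)\bigl(D_b(fg)\bigr)\,\rd\Pi_2=0 .
\]
The operator $D_b$ acts only on the momenta of the two roots. By a
monotone class argument, the factors $A$ in $f$ and $g$ may be replaced by
arbitrary bounded measurable functions of the other particles. The ergodic
component is such a function. So $(\nu_1\otimes\nu_2)(D_b(fg))=0$ for
$\Pi_2$-almost every pair. This is a closed condition on $(\nu_1,\nu_2)$,
so it holds on the support of $\Pi_2$.

Since $K=K_0*K_0$, Jensen's inequality shows that the mean of
$F(\gamma_1)F(\gamma_2)$ is at least $\bar\nu(F)^2$. This holds first for
bounded continuous $F$, and then for bounded measurable $F$. Thus
$\Pi_2(O\times O)\ge\Pi(O)^2$ for every open set $O$ of states, and
$(\nu,\nu)$ belongs to the support of $\Pi_2$ for almost every $\nu$.
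Writing $\xi\wedge\eta=\xi^1\eta^b-\xi^b\eta^1$, we arrive at the
integration-by-parts formula
\begin{equation}\label{eq:ibp}
\EE_+\otimes\EE_-\bigl[(p-p')\wedge(g\,\nabla_pf-f\,\nabla_{p'}g)\bigr]=0,
\qquad b=2,3 .
\end{equation}
It is valid for admissible momentum factors and arbitrary bounded factors
$A$.

Every momentum has a neighbourhood $O$ for which there is a ball $O'$,
charged by the momenta of species $-$, such that $p^1\ne p'^1$ on
$O\times O'$. Take $g=g(p')$ supported in $O'$, with $\EE_-g=0$. By
absolute continuity, the vector $\xi=\EE_-[p'g]$ can take any value in
$\RR^3$. Formula \eqref{eq:ibp} becomes
$\EE_+[\xi\wedge\nabla_pf]=\EE_+[af]$ for all $f$ supported in $O$, where
$a$ is an affine function of $p$ alone.

These identities determine all partial derivatives. So the conditional law
of $p$ given the other particles is, on $O$, a multiple of a fixed
positive smooth density. Since $\RR^3$ is connected, $p$ is independent of
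the other particles and has a smooth density $\re^{-\Psi_+}$. The same
holds for species $-$, with a density $\re^{-\Psi_-}$.

Now \eqref{eq:ibp} says that $\nabla\Psi_+(p)-\nabla\Psi_-(p')$ is parallel
to $p-p'$. Letting $p'\to p$ from different directions gives
$\nabla\Psi_+=\nabla\Psi_-$. It then shows that every vector is an
eigenvector of the Hessian. So the Hessian is a multiple of $I$ at each
point, and is therefore constant. It is positive because the densities are
integrable.
\end{proof}

\subsection{The positions}\label{sec:4.3}

\begin{theorem}\label{th:erg}
Given $U$, $V_0$ and $\varpi$, let $V$ be the smooth potential with
$0\le V-V_0\le\varpi$ constructed in Proposition~\textup{\ref{pr:V}}. Take
any regular family of initial laws, any averaging times
$T_\ell\ge\sqrt\ell$, and any local limit. Then almost every ergodic
component in which both species are present is a grand canonical Gibbs
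measure for $(U,V)$, with some temperature, activities and mean velocity.
\end{theorem}

\begin{proof}
Let $F$ be the force on the root. The time derivative of a simple test
function $f=\varphi(p)A$ is
\[
\cL f=A\,\nabla\varphi\cdot F+\varphi\sum_j(p_j-p)\cdot\nabla_jA .
\]
Let $\chi$ be a smooth function of the averages of simple test functions
$f^1,\dots,f^n$ over a smoothed cube of fixed size. It is bounded, so the
time average of its derivative tends to zero. That derivative passes to
the local limit, by Section~\ref{sec:4.1} and \eqref{eq:ss}. Letting the
cube grow and applying the ergodic theorem, we get
\begin{equation}\label{eq:liou}
\int\sum_a\partial_a\chi\bigl(\nu(f^1),\dots,\nu(f^n)\bigr)\,
\nu(\cL f^a)\,\Pi(\rd\nu)=0 .
\end{equation}

Consider a component as in Lemma~\ref{lm:max}, and put
$\nabla_0=-\sum_j\nabla_j$. Gaussian integration by parts gives
\[
\nu(\cL A)=0,\qquad
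\nu(\cL(\varphi A))=\EE[\nabla\varphi]\cdot J(A),\qquad
J(A):=\nu(FA+\beta^{-1}\nabla_0A).
\]
If $A$ and $A'$ refer to the same species, then
$X=\nu(\varphi A)\nu(A')-\nu(\varphi A')\nu(A)$ vanishes on all such
components. Apply \eqref{eq:liou} to $\chi X$, where the support of $\chi$
forces both densities to be positive. Only the term in which $X$ is
differentiated remains. The functions $\chi$ separate the components in
question, so almost surely $J(A)\nu(A')=J(A')\nu(A)$. Thus, for each
species, $J(A)=c\,\nu(A)$ with a constant vector $c$.

Fix a species. Let $\mathsf C(\rd q,\rd\gamma)$ be the reduced Campbell
measure of the positions, and $E(q|\gamma)$ the energy of a particle added
at $q$. Thus $F=-\nabla_qE$. By translation invariance, the last identity
gives
\[
\int\bigl(\nabla_q\psi+\beta(F-c)\psi\bigr)\,\rd\mathsf C=0
\]
for smooth cylinder functions $\psi(q,\gamma)$ that have compact support
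in $q$ and vanish when $q$ is close to a like particle.

So for almost every $\gamma$, the conditional measure of $q$ satisfies
$\nabla\mathsf C_\gamma=\beta(F-c)\mathsf C_\gamma$ away from the like
particles. The force is locally integrable for $\mathsf C_\gamma$, so this
measure has a density in $W^{1,1}_{\mathrm{loc}}$. Let $E_n$ be the energy
with $V$ truncated to $n$ terms of \eqref{eq:V}. Multiply the density by
$\re^{\beta E_n+\beta c\cdot q}$ and let $n\to\infty$. The products
converge locally, and their gradients tend to zero in
$L^1_{\mathrm{loc}}$. The complement of a discrete set is connected, and
hence
\[
\mathsf C(\rd q,\rd\gamma)=\re^{-\beta E(q|\gamma)-\beta c\cdot q}\,
\rd q\,\nu'(\rd\gamma)
\]
for some $\sigma$-finite measure $\nu'$.

Let $A\ge0$ be bounded and local. Let $\Lambda_n=n\Lambda$, where
$\Lambda$ is a closed cube not containing the origin. By ergodicity,
\[
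\rho_s\int A\,\rd\nu
=\lim_{n\to\infty}\int A(\gamma)\,\frac1{|\Lambda_n|}\int_{\Lambda_n}
\re^{-\beta E(q|\gamma)-\beta c\cdot q}\,\rd q\,\nu'(\rd\gamma).
\]
The averages of $\re^{-\beta E(q|\gamma)}$ over $\Lambda_n$ tend to a
positive constant for $\nu'$-almost every $\gamma$. This is the ergodic
theorem for $\nu$, whose conclusion is unaffected by removing one
particle. If $c\ne0$, choose $\Lambda\subset\{c\cdot q<0\}$. Fatou's lemma
then gives $\nu'=0$, which is impossible. So $c=0$.

Fatou's lemma now shows that $\nu'$ is finite, and dominated convergence
shows that $\nu'=z\nu$ for a constant $z>0$. This is the Nguyen--Zessin
equation for the positions. Together with Lemma~\ref{lm:max}, it proves
the theorem.
\end{proof}

\section{The Euler equations}\label{sec:5}

Section~\ref{sec:5.1} turns Theorem~\ref{th:erg} into balance laws that
hold for all regular data and all macroscopic times. The two Euler limits
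are deduced in Sections~\ref{sec:5.2} and~\ref{sec:5.3}.

\subsection{Macroscopic limits}\label{sec:5.1}

For a translation-invariant state $\nu$, let $\rho=\rho_++\rho_-$,
$m=\rho\bar p$, $e$ and $\mathsf s$ be its densities of mass, momentum,
energy and entropy. Let $F_{ij}$ be the force exerted on $i$ by $j$. The
internal energy and the internal stress are
\[
e_0=e-\tfrac12\rho|\bar p|^2,\qquad
\mathbb S=\nu\Bigl((p_i-\bar p)\otimes(p_i-\bar p)
+\tfrac12\sum_jx_{ij}\otimes F_{ij}\Bigr).
\]

\begin{lemma}\label{lm:pascal}
If $\nu$ is a Gibbs measure, then $\mathbb S$ is a multiple of the
identity. If only one species is present, then
$|\mathbb S|\le C(e_0+\rho)$.
\end{lemma}

\begin{proof}
The second assertion follows from $|x||\nabla U|\le C(U+1)$ and
\eqref{eq:ss}. In the first, the kinetic part is scalar. Apply a matrix
$A\in SL_3(\RR)$ to all positions. This changes neither the densities nor
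the entropy. By Proposition~\ref{pr:var}, the potential energy is
therefore minimal at $A=I$.

This energy is differentiable in $A$. For unlike pairs this holds because
the pair correlation is bounded and $(1+|x|)(V+|\nabla V|)$ is integrable.
For like pairs it holds by dominated convergence. The derivative vanishes
in all traceless directions, which is the assertion.
\end{proof}

We now measure length and time in units of $\ell$.

\begin{proposition}\label{pr:macro}
Let $(P_\ell)$ be regular and $T>0$. Along a subsequence there are laws
$\Pi_{t,x}$ on ergodic states, for $(t,x)\in[0,T]\times\TT^3$, and
measures $\mathcal D_t\ge0$ on $\TT^3$, with the following properties.
Brackets $\langle\cdot\rangle$ denote averages under $\Pi_{t,x}$.

\textup{(a)} Almost every state with $\rho_+\rho_->0$ is Gibbs.

\textup{(b)} At every time, the expected empirical measures of the two
species and of the momentum converge to $\langle\rho_\pm\rangle$ and
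$\langle m\rangle$. These are weakly continuous in $t$, and
\[
\partial_t\langle\rho\rangle+\Div\langle m\rangle=0,\qquad
\partial_t\langle m\rangle
+\Div\bigl(\langle\rho\,\bar p\otimes\bar p+\mathbb S\rangle
+\mathbb D_t\bigr)=0,
\]
where $|\mathbb D_t|\le C\mathcal D_t$ and $C$ depends only on $U$.

\textup{(c)} For almost every $t$, the limiting mean energy per unit
volume equals $\int\langle e\rangle\,\rd x+\mathcal D_t(\TT^3)$. The
limiting entropy of $P_\ell$ per unit volume is at most
$\int\langle\mathsf s\rangle\,\rd x$.
\end{proposition}

\begin{proof}
Weight the averages of Section~\ref{sec:4.1}, taken with $T_\ell=T\ell$,
by continuous functions of $(t,x)$. Along a subsequence all these averages
converge. Disintegration gives translation-invariant measures whose
integral over $(t,x)$ is a local limit. Let $\Pi_{t,x}$ be their ergodic
decompositions. Then (a) is Theorem~\ref{th:erg}.

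For a quantity carried by the particles, define its \emph{defect} as the
limit of its expected space-time empirical measure minus the measure given
by the local states. The defect is linear in the quantity, and it is
non-negative for non-negative quantities. Mass, momentum, local pair
counts, and the unlike energy and stress have no defect, by uniform
integrability and Section~\ref{sec:4.1}. Let $\mathcal D$ be the defect of
the energy. It has the form $\mathcal D_t\,\rd t$ because energy is
conserved. The kinetic and like stresses are bounded by a constant times
the energy plus local pair counts. So their defect is bounded by
$C\mathcal D$.

For a smooth vector field $w$, the microscopic time derivative of
$\sum w(q_i/\ell)\cdot p_i$ is
\[
\frac1\ell\sum_i\nabla w(q_i/\ell):p_i\otimes p_i
+\frac12\sum_{i,j}\bigl(w(q_i/\ell)-w(q_j/\ell)\bigr)\cdot F_{ij}.
\]
Use Taylor's formula for pairs at bounded distance. The distant pairs are
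controlled by the decay of the soft force and by Lemma~\ref{lm:force}.
This gives the momentum balance and asymptotic equicontinuity in time. The
mass balance is immediate.

It remains to prove the entropy bound. Let $\pi_\eta$ be the Poisson
measure with intensity $\re^{-\eta|p|^2/2}$. Relative entropy with respect
to $\pi_\eta$ equals minus the entropy, plus $\eta$ times the kinetic
energy, plus a constant times the volume. Per unit volume it is lower
semicontinuous under our averaging and limits, and it is affine. The
entropy of the finite system is constant in time. So its limit is at most
$\int\langle\mathsf s\rangle\,\rd x+\eta\,\mathcal D_t(\TT^3)$. Let
$\eta\to0$.
\end{proof}

For a smooth field $w(t,x)$, the balance laws give
\begin{multline}\label{eq:mod}
\frac{\rd}{\rd t}\int\bigl\langle\tfrac12\rho|w|^2-m\cdot w\bigr\rangle
=-\int(\partial_tw+w\cdot\nabla w)\cdot\langle m-\rho w\rangle\\
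-\int\nabla w:\bigl(\langle\rho\,(\bar p-w)\otimes(\bar p-w)
+\mathbb S\rangle+\mathbb D_t\bigr).
\end{multline}

\subsection{The incompressible limit}\label{sec:5.2}

Fix $\beta>0$ and $\lambda=(\lambda_+,\lambda_-)$ such that the pressure
$\Psi(\beta,\cdot)$ of the Appendix is differentiable at $\lambda$. By
convexity this holds for almost every $\lambda$, and no smallness of the
density is required. The partial derivatives $\bar\rho_\pm$ are the
equilibrium densities, which are positive.

For a vector field $w$ on $\TT^3$, let $\mu_\ell^w$ be obtained from the
Gibbs measure proportional to $\re^{\lambda_+N_++\lambda_-N_--\beta H}$ by
adding $w(q_i/\ell)$ to each momentum $p_i$.

\begin{theorem}\label{th:inc}
Let $u$ be a smooth solution on $[0,T]\times\TT^3$ of
\[
\partial_\tau u+u\cdot\nabla u+\nabla\varPi=0,\qquad\Div u=0 .
\]
For each $\delta>0$ take a regular family of initial laws, and let
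$P_\ell^\delta(\tau)$ be the law of the Newtonian system at microscopic
time $\ell\tau/\delta$. If
\[
\lim_{\delta\to0}\ \limsup_{\ell\to\infty}\ \frac1{\delta^2\ell^3}\,
\Ent\bigl(P_\ell^\delta(\tau)\,\big|\,\mu_\ell^{\delta u(\tau)}\bigr)=0
\]
holds for $\tau=0$, then it holds for all $\tau\in[0,T]$. Consequently,
for every continuous vector field $\phi$,
\[
\lim_{\delta\to0}\ \limsup_{\ell\to\infty}\ \EE_{P_\ell^\delta(\tau)}
\Bigl|\frac1{\ell^3}\sum_i\phi(q_i/\ell)\cdot
\Bigl(\frac{p_i}\delta-u(\tau,q_i/\ell)\Bigr)\Bigr|=0 .
\]
\end{theorem}

\begin{proof}
Put $I_0(\nu)=\Psi(\beta,\lambda)-\lambda_+\rho_+-\lambda_-\rho_-
+\beta e_0-\mathsf s$. Apply Proposition~\ref{pr:var} after removing the
mean velocity. At the parameters $(\beta,\lambda)$ it gives $I_0\ge0$. At
nearby values of $\lambda$, together with differentiability, it gives
\begin{equation}\label{eq:dens}
|\rho_\pm-\bar\rho_\pm|\le\eta+C_\eta I_0\qquad(\eta>0).
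\end{equation}
At the parameters $(\beta/2,\lambda_\pm+1)$ it gives
$e_0+\rho\le C(1+I_0)$. If one species is absent, then $I_0\ge c>0$ by
\eqref{eq:dens}, and so $|\mathbb S|\le CI_0$ by Lemma~\ref{lm:pascal}.

Fix $\delta$, put $w(t,x)=\delta u(\delta t,x)$, and apply
Proposition~\ref{pr:macro} on $[0,T/\delta]$ to any subsequence. For any
law $P$,
\[
\Ent(P|\mu_\ell^w)=\Ent(P|\mu_\ell^0)
+\beta\,\EE\sum_i\bigl(\tfrac12|w|^2-p_i\cdot w\bigr)(q_i/\ell),
\]
and the first term is conserved. Hence the relative entropy per unit
volume converges, along a further subsequence, to a continuous function
$h(t)$. Its derivative is $\beta$ times \eqref{eq:mod}. By
Proposition~\ref{pr:macro}(c),
\[
h(t)\ge\int\bigl\langle I_0+\tfrac\beta2\rho|\bar p-w|^2\bigr\rangle
+\beta\,\mathcal D_t(\TT^3)\qquad\text{for almost every }t .
\]

Gibbs states contribute nothing to $\nabla w:\mathbb S$, since their
stress is scalar and $\Div w=0$. So the second line of \eqref{eq:mod} is
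at most $C\delta h$. Let $\varPi$ have mean zero, evaluate it at time
$\delta t$, and put $\bar\rho=\bar\rho_++\bar\rho_-$. By the mass balance,
the first term on the right of \eqref{eq:mod} equals
\[
\delta^2\frac{\rd}{\rd t}\int\varPi\,\langle\rho-\bar\rho\rangle
-\delta^3\int(\partial_\tau\varPi+u\cdot\nabla\varPi)\,
\langle\rho-\bar\rho\rangle .
\]
Using \eqref{eq:dens}, for $t\le T/\delta$ we obtain
\[
h(t)\le h(0)+C\delta\int_0^th\,\rd s
+C\delta^2\Bigl(\eta+C_\eta\sup_{s\le t}h(s)\Bigr).
\]
For small $\delta$ the supremum can be absorbed. Gronwall's inequality
gives $\sup h\le C(h(0)+\eta\delta^2)$, with $C$ independent of $\eta$,
$\delta$ and the subsequence. This proves the first assertion.

Under $\mu_\ell^w$, the sum $X=\sum\phi\cdot(p_i-w)$ is a centred Gaussian
given the positions, with variance at most $CN$. Hence
$\log\EE\,\re^{a\delta|X|}\le Ca^2\delta^2\ell^3+\log2$ for small
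$a\delta$. Apply the entropy inequality and let $\ell\to\infty$,
$\delta\to0$ and $a\to0$, in this order. This proves the second assertion.
\end{proof}

\subsection{The compressible limit}\label{sec:5.3}

Put $\sigma=1+\alpha/3$. Let $a_*$ be the infimum of the energy per unit
volume for the potential $|x|^{-\alpha}$, over translation-invariant point
processes of unit density. Then $0<a_*<\infty$. Define
\[
\mathsf f(r)=a_*r^\sigma,\qquad\mathsf p(r)=(\sigma-1)\mathsf f(r).
\]
Let $(r,u)$, with $r>0$, be a smooth solution on $[0,T]\times\TT^3$ of the
isentropic Euler equations
\begin{equation}\label{eq:comp}
\partial_\tau r+\Div(ru)=0,\qquad
r(\partial_\tau u+u\cdot\nabla u)+\nabla\mathsf p(r)=0 .
\end{equation}
Here $r$ is the density of each species. With $c=n^{(\sigma-1)/2}$, the
functions $r_n(t,x)=nr(ct,x)$ and $w(t,x)=cu(ct,x)$ also solve
\eqref{eq:comp}. The modulated energy of the particle system at
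microscopic time $\ell t$ is
\[
h_\ell(t)=\frac1{\ell^3}\,\EE\Bigl[H+\sum_i
\bigl(\tfrac12|w|^2-p_i\cdot w-\mathsf f'(r_n)\bigr)(t,q_i/\ell)\Bigr]
+2\int\mathsf p(r_n(t,x))\,\rd x .
\]

\begin{theorem}\label{th:comp}
For each $n$ take a regular family with
$\limsup_\ell M_\ell/\ell^3=O(n^\sigma)$. If
\[
\lim_{n\to\infty}\ \limsup_{\ell\to\infty}\ n^{-\sigma}|h_\ell(\tau/c)|=0
\]
holds for $\tau=0$, then it holds for all $\tau\in[0,T]$. In the same
iterated limit, at microscopic time $\ell\tau/c$, the expected empirical
density of each species divided by $n$ converges weakly to $r(\tau)$. The
expected empirical momentum divided by $nc$ converges weakly to
$2r(\tau)u(\tau)$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{pr:macro} for fixed $n$, and let $h$ be the limit
of $h_\ell$. Split $e_0=e_K+e_U+e_V$ into its kinetic, like and unlike
parts. Write
$\mathsf f(\rho|r)=\mathsf f(\rho)-\mathsf f(r)-\mathsf f'(r)(\rho-r)\ge0$
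and $e_*=e_U-\mathsf f(\rho_+)-\mathsf f(\rho_-)$. For almost every $t$,
\begin{equation}\label{eq:h}
h=\int\Bigl\langle\tfrac12\rho|\bar p-w|^2+e_K+e_*+e_V
+\sum_\pm\mathsf f(\rho_\pm|r_n)\Bigr\rangle+\mathcal D_t(\TT^3).
\end{equation}
We have $|U(x)-|x|^{-\alpha}|\le C(1+|x|)^{-\alpha}$. By scaling and
\eqref{eq:ss}, it follows that $e_*\ge-\eta e_U-C_\eta$. So the negative
part of $e_*$ contributes $o(n^\sigma)$ to \eqref{eq:h}, and all the other
terms are non-negative.

From \eqref{eq:mod}, the mass balance and \eqref{eq:comp},
\[
h'=-\int\nabla w:\Bigl(\bigl\langle\rho\,(\bar p-w)\otimes(\bar p-w)
+\mathbb S-\mathsf p_1I\bigr\rangle+\mathbb D_t\Bigr),
\]
where
$\mathsf p_1=\sum_\pm\bigl(\mathsf p(r_n)+\mathsf p'(r_n)(\rho_\pm-r_n)\bigr)$.
For a Gibbs state $\mathbb S$ is scalar, and so is determined by its
trace. Near the origin $-x\cdot\nabla U=\alpha U$. Therefore
\[
\mathbb S-\mathsf p_1I=\Bigl(\tfrac23e_K+(\sigma-1)
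\Bigl(e_*+\sum_\pm\mathsf f(\rho_\pm|r_n)\Bigr)+\mathsf r\Bigr)I .
\]
For any $j$, the remainder $\mathsf r$ is bounded by $C_j$ times the mean
of $n_Q^2$, plus the stress of the hard forces of layers $k>j$. By
\eqref{eq:ss} and Lemma~\ref{lm:force}, the space-time average of
$\langle|\mathsf r|\rangle$ is at most
$C_j(\eta n^\sigma+C_\eta)+C2^{-j}n^\sigma$. Hence it is $o(n^\sigma)$.

If one species is absent, then
$\sum_\pm\mathsf f(\rho_\pm|r_n)\ge\mathsf p(r_n)\ge C^{-1}n^\sigma$. In
that case Lemma~\ref{lm:pascal} bounds $|\mathbb S|+|\mathsf p_1|$ by a
constant times $e_K+|e_*|+\sum_\pm\mathsf f(\rho_\pm|r_n)$.

Since $|\nabla w|\le Cc$, we conclude that
\[
h(t)\le h(0)+Cc\int_0^th\,\rd s+o(n^\sigma),\qquad t\le T/c .
\]
Gronwall's inequality and \eqref{eq:h} give $\sup|h|=o(n^\sigma)$. The
terms $\mathsf f(\rho_\pm|r_n)$ and $\rho|\bar p-w|^2$ in \eqref{eq:h}
then give the convergence of the densities and of the momentum. This holds
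first for almost every time, and then for every time by weak continuity.
\end{proof}

\begin{remark}
Initial laws as in Theorem~\ref{th:inc} are given by
$\mu_\ell^{\delta u(0)}$, conditioned on $\{\cE\le\ell^4\}$. For
Theorem~\ref{th:comp}, fill small cubes with nearly minimizing
configurations of each species at density $nr(0,x)$. Displace the
particles independently by a small fraction of their spacing, give them
Gaussian momenta with mean $cu(0,x)$ and unit variance, and condition in
the same way.
\end{remark}

\appendix
\section{Gibbs measures and entropy}

A measure $\nu$ on $\varGamma$ is a grand canonical Gibbs measure with
parameters $(\beta,\lambda_\pm)$ if its conditional distributions in
bounded regions are proportional to
$\re^{\lambda_+N_++\lambda_-N_--\beta H}$, where $H$ includes the
interaction with the exterior. Adding $\bar p$ to all momenta gives the
Gibbs measures with mean velocity $\bar p$.

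By the theorem of Nguyen and Zessin \cite{NZ}, the Gibbs property of the
positions is equivalent to the identity
$\mathsf C(\rd q,\rd\gamma)=z\,\re^{-\beta E(q|\gamma)}\rd q\,\nu(\rd\gamma)$
for each species, with an activity $z$ depending on the species. Since our
potentials are non-negative, it follows that the correlation functions are
bounded by products of activities.

We use the following standard facts about entropy relative to a Poisson
measure; see \cite{GZ}. It is superadditive over disjoint regions. For
translation-invariant measures its density exists and is lower
semicontinuous. This density is the average of its values over any
decomposition into translation-invariant measures. Bounds on the entropy
in every cube give compactness for convergence on bounded local functions.
The entropy density $\mathsf s$ is taken with respect to the
Lebesgue--Poisson measure, with the physical sign.

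The next statement is classical \cite{Ru}. We indicate the proof because
our unlike potential is not even.

\begin{proposition}\label{pr:var}
The logarithm of the grand canonical partition function per unit volume
has a finite convex limit $\Psi$, which is the same for free and periodic
boundary conditions. Every translation-invariant $\nu$ of finite energy
satisfies
\[
\mathsf s+\lambda_+\rho_++\lambda_-\rho_--\beta e\le\Psi(\beta,\lambda),
\]
with equality if $\nu$ is a Gibbs measure with these parameters.
\end{proposition}

\begin{proof}
Deleting the interactions between the cubes of a partition decreases the
energy. This gives the existence of the free limit by subadditivity, and
the upper bound on tori. With the finite-volume variational inequality it
also gives the stated inequality.

For the converse bounds, fill a large region $\Lambda$ with cubes of side
$b$, separated from one another and from the exterior by corridors of
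width $1$. Put independent free Gibbs samples in these cubes. Their
one-point densities are bounded. So their mean interaction with one
another, and with any exterior configuration of bounded mean density, is
$O(|\Lambda|/b)$. This trial measure gives the lower bound
$|\Lambda|(\Psi-o(1))$, as $b\to\infty$, for the logarithm of the periodic
partition function. It gives the same bound for the mean logarithm of the
partition function with a $\nu$-distributed exterior.

If $\nu$ is Gibbs, its entropy in $\Lambda$ is at least its conditional
entropy given the exterior. The latter equals that mean logarithm plus the
mean of $\beta H-\lambda_+N_+-\lambda_-N_-$. Dividing by $|\Lambda|$ gives
equality in the limit.
\end{proof}

\end{document}
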